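# Gepner stability conditions for all weighted homogeneous polynomials: existence and uniqueness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Toda conjectured that the category of graded matrix factorizations of a weighted homogeneous isolated singularity carries a Bridgeland stability condition of Gepner type. He also suggested that it is unique up to shift. Existence was recently proved when all weights equal one. We prove both existence and uniqueness for arbitrary positive weights. The results also hold for non-isolated singularities and for gradings by any finitely generated abelian group. The proof adds one variable at a time, using the master space that Hirano and Ouchi attach to sums of potentials that are not of Thom–Sebastiani type.

## 1. Introduction

### 1.1 The problem and previous results

Let $W\in\mathbb C[x_1,\dots,x_n]$ be weighted homogeneous of degree $d$, with $\deg x_i=a_i>0$ and an isolated singularity at the origin. The homotopy category $\mathrm{MF}^{\mathbb Z}(W)$ of graded matrix factorizations has a grade shift functor $\tau$ with $\tau^d=[2]$.

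**Conjecture** (Toda [To1, Conjecture 1.2]). *There is a stability condition $(Z_G,\mathcal P_G)$ on $\mathrm{MF}^{\mathbb Z}(W)$ with $Z_G(X)=\operatorname{str}(e^{2\pi i/d}\colon X\to X)$ and $\tau\mathcal P_G(\phi)=\mathcal P_G(\phi+2/d)$.*

For a Calabi–Yau hypersurface this stability condition should represent the Gepner point of the stringy Kähler moduli space. Toda adds that one may expect it to be unique up to shift [To1, §1.3].

Existence was known in the following cases.

- ADE singularities, by Takahashi and Kajiura–Saito–Takahashi [Ta, KST].
- Twelve low-dimensional weight systems, and cubic surfaces, cubic threefolds and certain cubic fourfolds, by Toda [To1, To2].
- Cubic fivefolds, by P. Liu [LiuP], and quintic threefolds, in a preprint of OpenAI [OAI].
- Fano hypersurfaces of degrees $3,4,6$ and quartic double fivefolds, by Wu [Wu].
- All smooth hypersurfaces with $a_1=\dots=a_n=1$, by Aravena, Liu and Tevelev [ALT]. This is the strongest previous result.

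The constructions of [ALT] and [Wu] start from a Fermat polynomial and pass to hyperplane sections. Every variable in such a model has weight dividing $d$. This excludes, for example, the chain polynomial $x^3+xy^5$, the loop polynomial $x^3y+xy^4$, and the Calabi–Yau threefolds of degree $7$ in $\mathbb P(1,1,1,2,2)$.

To my knowledge, uniqueness was known only in special cases, such as Dynkin quivers [Qiu] and cubic threefolds [FP, JLLZ]. For cubic fivefolds, uniqueness of the Serre-invariant orbit is raised as a question in [LiuP, Remark 5.6].

### 1.2 Results

Fix a finitely generated abelian group $L$, an element $c\in L$, and a homomorphism $R\colon L\to\mathbb Q$ with $R(c)=2$. Let $S=\mathbb C[x_1,\dots,x_n]$ be $L$-graded with homogeneous variables. We assume that $S$ is *positive*:
$$\theta_i:=R(\deg x_i)>0\quad\text{for all } i.$$
Let $W\in S_c$ be arbitrary, possibly zero. Write $\mathrm{MF}^L(S,W)$ for the homotopy category of graded matrix factorizations $X^0\to X^1\to X^0(c)$. Toda's setting is $L=\mathbb Z$, $c=d$, $R(l)=2l/d$.

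If $X^0=\bigoplus S(l_k)$ and $X^1=\bigoplus S(l'_k)$, the numbers $R(l_k)$ and $R(l'_k)-1$ are the *charges* of $X$. Put
$$Z_G(X)=\sum_k e^{i\pi R(l_k)}-\sum_k e^{i\pi R(l'_k)}.$$
Let $\operatorname{rk}X$ be the total rank of a minimal representative of $X$. Let $R^-(X)$ and $R^+(X)$ be the least and greatest charges of that representative.

All stability conditions in this paper satisfy the support property with respect to some lattice of finite rank. The lattice may depend on the stability condition. We call $(Z,\mathcal P)$ *Gepner* if, for all $l\in L$,
$$\mathcal P(\phi)(l)=\mathcal P(\phi+R(l)),\qquad Z(X(l))=e^{i\pi R(l)}Z(X).$$
We write $\phi^\pm(X)$ for the extreme Harder–Narasimhan (HN) phases of $X$, and $m(X)$ for its mass.

**Theorem A (existence).** *The category $\mathrm{MF}^L(S,W)$ has a Gepner stability condition $\sigma_G$ with central charge $Z_G$. Put $\epsilon=\sum_i\max\{0,(1-\theta_i)/2\}$. There is a constant $C$ such that every $X\ne0$ satisfies*
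$$0\le\phi^-(X)-R^-(X)\le\epsilon,\qquad 0\le R^+(X)-\phi^+(X)\le\epsilon,\qquad \operatorname{rk}X\le C\,m(X).$$

**Theorem B (uniqueness).** *Assume $\theta_i<2$ for all $i$. Then every Gepner stability condition on $\mathrm{MF}^L(S,W)$ lies in the $\mathbb C$-orbit of $\sigma_G$. Those with central charge $Z_G$ are exactly the even shifts of $\sigma_G$. Every graded automorphism of $S$ fixing $W$ preserves $\sigma_G$.*

**Corollary C.** *Toda's conjecture holds for every weighted homogeneous isolated singularity, and the stability condition is unique up to even shift. It is numerical and has the support property on the full numerical Grothendieck group. For every object $G$ there is a constant $C_G$ with*
$$\sum_k\dim\operatorname{Hom}(G,X[k])\le C_G\,m(X)\quad\text{for all }X.$$

Let $Y$ be the stack $\{W=0\}\subset\mathbb P(a_1,\dots,a_n)$. By Orlov's theorem [Or], $\mathrm{MF}^{\mathbb Z}(W)$ is $D^b(Y)$ if $\sum a_i=d$, and is the Kuznetsov component of $Y$ if $\sum a_i>d$. So Corollary C applies to all quasi-smooth Calabi–Yau and Fano weighted hypersurfaces.

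A stability condition is *Serre-invariant* if the Serre functor preserves its $\widetilde{\mathrm{GL}}{}^+_2(\mathbb R)$-orbit.

**Corollary D.** *In Toda's setting $\sigma_G$ is Serre-invariant. If $d\ge3$ and $\gcd(\sum a_i,d)=1$, the Serre-invariant stability conditions form a single $\widetilde{\mathrm{GL}}{}^+_2(\mathbb R)$-orbit.*

Cubic fivefolds have $\sum a_i=7$ and $d=3$, so this answers the question in [LiuP].

### 1.3 Method and credits

Hirano and Ouchi [HO] study a potential $W_0+F$, where $F$ involves the old variables and is homogeneous of degree $N$ in a new variable $t$. They pass to a master space with potential $W_0+Fu$ and an extra $\mathbb G_m$-action. The locus $u\ne0$ recovers $W_0+F$, while the stratum $u=0$ sees only $W_0$. From this they obtain semiorthogonal decompositions, and they induct on the number of variables.

We use the same space to transport stability conditions. After the cover $u\mapsto u^N$ their potential becomes $W|_{x=tu}$, which makes sense for any dependence of $W$ on $x$. The proof has three parts.

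1. We construct a Gepner stability condition on the stratum $u=0$ (§3). Its category is the product of $\mathrm{MF}(W_0)$ with $D^b([\mathbb A^1/\mathbb G_m])$. This factor is not proper, and it accommodates every positive rational weight. The construction is related to the products with curves in [LiuY] and with the quiver $A_{d-1}$ in [ALT]. It uses the quadratic form technique of [BMS].
2. We pass from $u=0$ to $u\ne0$ by Langton's modifications [La], minimizing mass (§4). A general transport theorem of this kind is due to Haiden, Katzarkov, Kontsevich and Pandit [HKKP]. We give a direct proof in our graded situation.
3. We reverse the induction using Knörrer periodicity and the explicit functor $\psi$ of [HO, §4.1]. This gives uniqueness (§5).

The intermediate potentials usually have non-isolated singularities. So the generality of Theorem A is needed even to prove Corollary C.

## 2. Preliminaries

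### 2.1 Matrix factorizations

Put $\hat L=(L\oplus\mathbb Zh)/(2h-c)$ and $R(h)=1$. The subgroup $L\subset\hat L$ has index two, which defines a parity. A matrix factorization is the same as a finitely generated free $\hat L$-graded $S$-module $X$ with an endomorphism $\delta$ of degree $h$ such that $\delta^2=W$. If $X=\bigoplus S(m_k)$, its charges are the numbers $R(m_k)$, and $Z_G(X)=\sum e^{i\pi R(m_k)}$.

The shift is $X[1]=(X(h),-\delta)$. The complex $\operatorname{hom}^\bullet(X,Y)$ consists in degree $k$ of the maps of degree $kh$, with differential $f\mapsto\delta f-(-1)^kf\delta$. Its cohomology is $\operatorname{Hom}^k(X,Y)=\operatorname{Hom}(X,Y[k])$. The graded pieces of a positive ring are finite-dimensional, so each $\operatorname{hom}^k(X,Y)$ is finite-dimensional.

Let $\mathfrak m=(x_1,\dots,x_n)$. A factorization is *minimal* if $\delta\equiv0\bmod\mathfrak m$. It is *elementary* if it has a homogeneous basis $e,f$ with $\delta e=f$ and $\delta f=We$. Elementary factorizations are contractible. We use two standard facts over a positive ring (cf. [Ei]).

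**(M1)** Every factorization is a direct sum of a minimal one and elementary ones. A homotopy equivalence between minimal factorizations is an isomorphism.

**(M2)** The category $\mathrm{MF}^L(S,W)$ is idempotent complete. Indeed, idempotents lift to the finite-dimensional algebra of closed endomorphisms of degree zero, and graded projective modules are free.

### 2.2 Stability conditions

The support property for $\sigma=(Z,\mathcal P)$ on $\mathcal D$ means that $Z$ factors through a map $v\colon K_0(\mathcal D)\to\Lambda$ to a lattice of finite rank, with $\|v(E)\|\le C|Z(E)|$ for all semistable $E$. It follows that $\|v(X)\|\le C\,m(X)$ for all $X$. We set $\phi^-(0)=+\infty$ and $\phi^+(0)=-\infty$. We use the following facts.

**(S1)** Semistable objects of bounded mass have finitely many classes in $\Lambda$. Hence each $\mathcal P(\phi)$ has finite length. Also, finite sums of masses of semistable objects take only finitely many values below any bound.

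**(S2)** [Br1, Lemma 6.4] Two stability conditions $\sigma,\sigma'$ with the same central charge are equal if $\sup_{X\ne0}|\phi^\pm_\sigma(X)-\phi^\pm_{\sigma'}(X)|<1$.

**(S3)** [Br1, §§7–8], [Br2, §9] For fixed $(\Lambda,v)$, the space of stability conditions is topologized by the generalized metric
$$\operatorname{dist}(\sigma,\sigma')=\sup_{X\ne0}\Big\{|\phi^\pm_\sigma(X)-\phi^\pm_{\sigma'}(X)|,\ \Big|\log\frac{m_\sigma(X)}{m_{\sigma'}(X)}\Big|\Big\}.$$
The central charge map is a local homeomorphism. For a fixed object, semistability is a closed condition and stability is an open condition.

**(S4)** [BMS, Proposition A.5], [Ba, Theorem 1.2] Let $Q$ be a quadratic form on $\Lambda_{\mathbb R}$ which is nonnegative on all $\sigma$-semistable objects. Let $Z_\lambda$ be a path of central charges starting at $Z$, such that $Q$ is negative definite on every $\ker Z_\lambda$. Then the path lifts uniquely to a path $\sigma_\lambda$ starting at $\sigma$, and $Q$ is nonnegative on all $\sigma_\lambda$-semistable objects.

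The inequality in the next lemma is due to Ikeda [Ik]. For strictness compare [HKKP, §2].

**Lemma 2.1.** *Let $B\to X\to A\xrightarrow{\gamma}B[1]$ be a triangle. Then $m(X)\le m(A)+m(B)$. The inequality is strict if $\gamma\ne0$ and $\phi^-(A)>\phi^+(B)$.*

*Proof.* For $s\in\mathbb R$, the function $f_s=\operatorname{Im}(e^{-i\pi s}Z)$ is additive and nonnegative on the heart $\mathcal P((s,s+1])$. Let $H^k_s$ be the cohomology functors of this heart. If $X$ has HN factors $X_j$ of phases $\phi_j$, then
$$\ell_s(X):=\sum_kf_s(H^k_sX)=\sum_j|Z(X_j)|\,|\sin\pi(\phi_j-s)|.$$
This function of $s$ is continuous and $1$-periodic, with integral $\frac2\pi m(X)$ over a period. The long exact sequence gives
$$\ell_s(A)+\ell_s(B)-\ell_s(X)=2\sum_kf_s\big(\operatorname{im}(H^k_sA\to H^{k+1}_sB)\big)\ge0.$$
Integrating proves the inequality.

For strictness choose $s$ with $\phi^+(B)<s<\phi^-(A)$. Then $\operatorname{Hom}(A,B[1])=\operatorname{Hom}(H^0_sA,H^1_sB)$, so $H^0_s\gamma$ has a nonzero image $I$. Since $I\subset H^1_sB$, we have $\phi^+(I)<s+1$. Hence $f_s(I)>0$, and the integral is positive. ∎

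## 3. The stratum $u=0$

Let $S'$ be a positive $L$-graded polynomial ring and let $W_0\in S'_c$. Let $\sigma=(Z,\mathcal P)$ be a Gepner stability condition on $\mathcal C=\mathrm{MF}^L(S',W_0)$, with class map $v$ to a lattice $\Lambda$. Fix a rational number $\theta>0$ and put
$$\epsilon_\theta=\max\{0,(1-\theta)/2\}.$$

Let $L'=L\oplus\mathbb Z$, with $R(l,j)=R(l)+\theta j$. Grade $S'[t]$ by placing $S'$ in degrees $L\oplus0$ and setting $\deg t=(0,1)$. We will construct a Gepner stability condition on
$$\mathcal T=\mathrm{MF}^{L'}(S'[t],W_0).$$

### 3.1 The graded affine line

Let $\mathcal B$ be the bounded derived category of finitely generated graded $\mathbb C[t]$-modules. Every object is a direct sum of shifts of the modules
$$O(j)=\mathbb C[t](j),\qquad T_{j,k}=\operatorname{coker}\big(t^{k-j}\colon O(j)\to O(k)\big)\quad(j<k).$$
Define $z\colon K_0(\mathcal B)\to\mathbb C$ by $z(O(j))=e^{i\pi\theta j}$. We call the following objects and their shifts *basic*, and assign them phases $\varphi$, with $\varphi(M[1])=\varphi(M)+1$:
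$$\varphi(O(j))=\theta j,\qquad \varphi(T_{j,k})=\frac{\theta(j+k)+1}{2}\quad\text{when }\theta(k-j)<1.$$
For basic $M$ we have $z(M)\in\mathbb R_{>0}e^{i\pi\varphi(M)}$. For basic $T_{j,k}$ we have
$$\theta k<\varphi(T_{j,k})<\theta j+1.\tag{3.1}$$
Let $\rho(\phi)$ be the extension closure of the basic objects of phase $\phi$.

**Lemma 3.1.** *The subcategories $\rho(\phi)$ form a slicing of $\mathcal B$, and $\rho(\phi)(1)=\rho(\phi+\theta)$. Moreover*
$$\phi^+_\rho(T_{j-1,j})=\theta j+\epsilon_\theta,\qquad \phi^-_\rho(T_{j,j+1}[-1])=\theta j-\epsilon_\theta.$$

*Proof.* Let $M$ be a basic module. If $\operatorname{Hom}(O(j),M)\ne0$, then $\theta j\le\varphi(M)$ by (3.1).

Let $T_{j,k}$ be basic. The space $\operatorname{Ext}^1(T_{j,k},M)$ is a quotient of $\operatorname{Hom}(O(j),M)$. If it is nonzero, then $\varphi(T_{j,k})<\theta j+1\le\varphi(M[1])$. If $\operatorname{Hom}(T_{j,k},T_{j',k'})\ne0$, then $j\le j'$ and $k\le k'$. All other morphism spaces between basic objects vanish. So nonzero morphisms do not decrease the phase.

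If $\theta(k-j)=1$, the triangle $O(k)\to T_{j,k}\to O(j)[1]$ shows that $T_{j,k}\in\rho(\theta k)$. If $\theta(k-j)>1$, this triangle is an HN filtration. The remaining assertions follow from these descriptions. ∎

Choose an integer $N\ge1$ with $N\theta\in\mathbb Z$. All phases of $\rho$ lie in $\frac1{2N}\mathbb Z$. Let $\mathcal H=\rho([0,1))$. Its phases lie in an open interval $(\beta,\beta+\eta)$ with $0<\eta<1$. Define homomorphisms $a,b\colon K_0(\mathcal B)\to\mathbb R$ by
$$z=e^{i\pi\beta}(a+e^{i\pi\eta}b).$$
Both are positive on the basic objects in $\mathcal H$, and $z$ takes only finitely many values on basic objects. So there is $a_0>0$ such that
$$a(M)\ge a_0\quad\text{and}\quad b(M)\ge a_0\qquad\text{for all }0\ne M\in\mathcal H.\tag{3.2}$$
In particular $\mathcal H$ has finite length. Its simple objects are basic. On $\mathcal H$, the argument of $z$ is an increasing function of $b/a$.

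### 3.2 The product

Represent objects of $\mathcal B$ by bounded complexes of free modules, and place cohomological degree $k$ in degree $kh$. The tensor product over $\mathbb C$, with the usual sign, is a functor $\boxtimes\colon\mathcal C\times\mathcal B\to\mathcal T$. It is exact in each variable, and $(E\boxtimes M)(l,j)=E(l)\boxtimes M(j)$. The morphism complexes are tensor products, so
$$\operatorname{Hom}^\bullet(E\boxtimes M,E'\boxtimes M')=\operatorname{Hom}^\bullet(E,E')\otimes\operatorname{Hom}^\bullet(M,M').\tag{3.3}$$

For $X\in\mathcal T$, let $r_jX\in\mathcal C$ be the part of $X/tX$ of $\mathbb Z$-degree $-j$. The functors $r_j$ are exact, and $r_jX=0$ for almost all $j$. A component of $\delta$ from $S'[t](m,j)$ to $S'[t](m',j')$ vanishes unless $j'\ge j$. Therefore
$$X\text{ is an iterated extension of the objects }r_jX\boxtimes O(j).\tag{3.4}$$
For $F\in\mathcal C$ we also have
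$$\operatorname{Hom}(X,F\boxtimes T_{j-1,j})=\operatorname{Hom}(r_jX,F),\qquad \operatorname{Hom}(F\boxtimes T_{j,j+1}[-1],X)=\operatorname{Hom}(F,r_jX).\tag{3.5}$$
Indeed, in each case the complex computing the left side is the cone of an injective chain map, multiplication by $t$. Its cokernel is the complex computing the right side.

Define
$$Z_{\mathcal T}(X)=\sum_je^{i\pi\theta j}Z(r_jX),\qquad \mu(X)=\sum_jm_\sigma(r_jX),$$
$$\alpha^-(X)=\min_j\big(\phi^-_\sigma(r_jX)+\theta j\big),\qquad \alpha^+(X)=\max_j\big(\phi^+_\sigma(r_jX)+\theta j\big).$$

**Proposition 3.2.** *There is a Gepner stability condition $\sigma_{\mathcal T}=(Z_{\mathcal T},\mathcal P_{\mathcal T})$ on $\mathcal T$ such that*
$$\mathcal P(\phi)\boxtimes\rho(\phi')\subset\mathcal P_{\mathcal T}(\phi+\phi').\tag{P}$$
*It satisfies $\mu(X)\le C\,m(X)$ for some constant $C$. For $X\ne0$,*
$$0\le\phi^-(X)-\alpha^-(X)\le\epsilon_\theta,\qquad 0\le\alpha^+(X)-\phi^+(X)\le\epsilon_\theta.\tag{3.6}$$

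*Proof.* Put
$$U(X)=\sum_ja(O(j))Z(r_jX),\qquad V(X)=\sum_jb(O(j))Z(r_jX),\qquad Z_\lambda=U+e^{i\pi\lambda}V.$$
Then $U(E\boxtimes M)=Z(E)a(M)$ and $V(E\boxtimes M)=Z(E)b(M)$. Also $Z_{\mathcal T}=e^{i\pi\beta}Z_\eta$.

The coefficients $a(O(j))$ and $b(O(j))$ depend only on $j$ modulo $2N$. So $U$ and $V$ factor through
$$v'(X)=\Big(\sum_{j\equiv k}v(r_jX)\Big)_{k\in\mathbb Z/2N}\in\Lambda^{2N}.$$
We use the image of $v'$ as our lattice. There is a constant $C_1$ with $\|v'(X)\|\le C_1\mu(X)$.

We first construct a stability condition at $\lambda=0$, and then deform it to $\lambda=\eta$.

**Step 1: the stability condition at $\lambda=0$.** Let $\mathcal P_0(\phi)$ be the extension closure of the objects $E\boxtimes\Sigma$, where $E\in\mathcal P(\phi)$ and $\Sigma\in\mathcal H$ is simple. By (3.3) there are no morphisms from $\mathcal P_0(\phi)$ to $\mathcal P_0(\phi')$ when $\phi>\phi'$.

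We construct HN filtrations. By (3.4), every $X$ has a finite filtration whose successive factors, starting from the subobject, are $E_k\boxtimes\Sigma_k$. Here $E_k\ne0$ is semistable of some phase $\phi_k$ and $\Sigma_k\in\mathcal H$ is simple. By (S1) we may choose such a filtration minimizing $\sum_k|Z(E_k)|$. Among these, choose one with the fewest pairs $k<k'$ such that $\phi_k<\phi_{k'}$.

Suppose that $\phi_k<\phi_{k+1}$. By (3.3), the extension of these two adjacent factors is classified by an element of
$$\operatorname{Hom}^1(E_{k+1},E_k)\otimes\operatorname{Hom}(\Sigma_{k+1},\Sigma_k).$$
If this element is zero, we can exchange the two factors and reduce the number of pairs. Otherwise $\Sigma_{k+1}\cong\Sigma_k$, and the extension is $E\boxtimes\Sigma_k$ for a nonsplit triangle $E_k\to E\to E_{k+1}$. Lemma 2.1 gives $m(E)<|Z(E_k)|+|Z(E_{k+1})|$, so inserting the HN filtration of $E$ reduces the sum. Both cases contradict our choice.

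Thus the phases are nonincreasing, and $\mathcal P_0$ is a slicing.

Now let $0\ne X\in\mathcal P_0(\phi)$. The function $\mu$ is subadditive in triangles by Lemma 2.1. Since $\Sigma$ is basic, $\mu(E\boxtimes\Sigma)\le2|Z(E)|$ for semistable $E$. Together with (3.2) this gives
$$U(X),V(X)\in\mathbb R_{>0}e^{i\pi\phi},\qquad |U(X)|,\,|V(X)|\ge\tfrac{a_0}2\,\mu(X).\tag{3.7}$$
So $\sigma_0=(Z_0,\mathcal P_0)$ is a stability condition with the support property for $v'$. Moreover $\mu\le\frac2{a_0}m_{\sigma_0}$ on all objects.

**Step 2: deformation.** For $0<\nu<\frac12$ consider the quadratic form
$$Q_\nu=\operatorname{Re}\big(e^{-i\pi\nu}U\overline V\big)-\kappa_\nu\|\cdot\|^2.$$
By (3.7) it is nonnegative on $\sigma_0$-semistable objects if $\kappa_\nu>0$ is small. On $\ker Z_\lambda$ it equals
$$-\cos\big(\pi(\lambda-\nu)\big)|V|^2-\kappa_\nu\|\cdot\|^2,$$
which is negative definite for $0\le\lambda\le\nu+\frac12$.

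Apply (S4). By uniqueness of path lifting, the lifts for different $\nu$ agree. We obtain a path $\sigma_\lambda=(Z_\lambda,\mathcal P_\lambda)$ for $0\le\lambda<1$. Letting $\nu\to\frac12$ gives
$$\Delta(X):=\operatorname{Im}\big(U(X)\overline{V(X)}\big)\ge0\quad\text{for every }\sigma_\lambda\text{-semistable }X.\tag{3.8}$$

Put $\mathcal P_{\mathcal T}(\phi)=\mathcal P_\eta(\phi-\beta)$. This defines a stability condition $\sigma_{\mathcal T}$ with central charge $Z_{\mathcal T}$. The endpoints of a path are at finite distance, so $\mu\le C\,m_{\sigma_{\mathcal T}}$.

**Step 3: property (P).** It suffices to treat $Y=E\boxtimes M$, where $E$ is $\sigma$-stable of phase $\phi$ and $0\ne M\in\mathcal H$ is $\rho$-semistable. Note that $Y\in\mathcal P_0(\phi)$.

We first determine the subobjects of $Y$ in the abelian category $\mathcal P_0(\phi)$. Consider the objects $E'\boxtimes\Sigma$ with $E'\in\mathcal P(\phi)$ stable and $\Sigma$ simple. Every nonzero object of $\mathcal P_0(\phi)$ has a subobject of this form. By (3.3), every nonzero map between two of them is an isomorphism. Hence they are simple.

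By (3.3) again, the exact functor $E\boxtimes-\colon\mathcal H\to\mathcal P_0(\phi)$ is fully faithful. A simple subobject of $Y$ is a composition factor, so it comes from a simple subobject of $M$. Induction on the length of $M$ now shows that every subobject of $Y$ is $E\boxtimes M'$ for some $M'\subset M$.

Let $J\subset(0,1)$ be the set of $\lambda$ for which $Y$ is $\sigma_\lambda$-semistable. It is closed in $(0,1)$.

*The set $J$ contains all small $\lambda>0$.* Put $s=\operatorname{dist}(\sigma_0,\sigma_\lambda)$, and let $Y_1,\dots,Y_p$ be the $\sigma_\lambda$-HN factors of $Y$. The $\sigma_0$-HN factors of each $Y_k$ have mass at most $e^{2s}m_{\sigma_0}(Y)$ and phase within $2s$ of $\phi$. By (S1), these phases all equal $\phi$ when $\lambda$ is small. Then all $Y_k$ lie in $\mathcal P_0(\phi)$, so $Y_1=E\boxtimes M'$ with $M'\subset M$.

Since $M$ is $\rho$-semistable, $b(M')/a(M')\le b(M)/a(M)$. Hence $\arg Z_\lambda(Y_1)\le\arg Z_\lambda(Y)$, with arguments taken near $\pi\phi$. This forces $p=1$.

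*The set $J$ is open.* Let $\lambda\in J$, and let $Y_k$ now be the $\sigma_\lambda$-stable factors of $Y$. Put $y=V/Z_\lambda$. Substituting $U=Z_\lambda-e^{i\pi\lambda}V$ gives
$$\Delta/|Z_\lambda|^2=-\operatorname{Im}y-\sin(\pi\lambda)|y|^2.$$
By (3.8), the points $y(Y_k)$ lie in the closed disc where the right side is nonnegative. The point $y(Y)$ lies on its boundary, because $U(Y)/V(Y)=a(M)/b(M)$ is real. It is also a convex combination of the $y(Y_k)$, with positive weights $Z_\lambda(Y_k)/Z_\lambda(Y)$. By strict convexity, $y(Y_k)=y(Y)$ for all $k$.

Thus each pair $(U(Y_k),V(Y_k))$ is a positive real multiple of $(U(Y),V(Y))$. For $\lambda'$ near $\lambda$, the $Y_k$ are therefore $\sigma_{\lambda'}$-stable of one common phase. So $\lambda'\in J$.

It follows that $J=(0,1)$. By continuity, the $\sigma_\lambda$-phase of $Y$ is $\phi+\frac1\pi\arg\big(a(M)+e^{i\pi\lambda}b(M)\big)$. Taking $\lambda=\eta$ proves (P).

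**Step 4: the bounds (3.6) and the Gepner property.** We show that *every* stability condition satisfying (P) satisfies (3.6).

By (3.4) and (P), we have $\phi^-(X)\ge\alpha^-(X)$ and $\phi^+(X)\le\alpha^+(X)$.

Suppose $r_jX\ne0$, and let $F$ be its last HN factor. By (3.5), $\operatorname{Hom}(X,F\boxtimes T_{j-1,j})\ne0$. Lemma 3.1 and (P) then give
$$\phi^-(X)\le\phi^-_\sigma(r_jX)+\theta j+\epsilon_\theta.$$
The first HN factor and the second formula in (3.5) give $\phi^+(X)\ge\phi^+_\sigma(r_jX)+\theta j-\epsilon_\theta$ in the same way. This proves (3.6).

The functions $\alpha^\pm$ depend only on $\sigma$, and $\epsilon_\theta<1$. By (S2), $\sigma_{\mathcal T}$ is the only stability condition with central charge $Z_{\mathcal T}$ satisfying (P).

Finally let $\gamma\in L'$. Since $\sigma$ is Gepner, $Z_{\mathcal T}(X(\gamma))=e^{i\pi R(\gamma)}Z_{\mathcal T}(X)$. So the slicing $\phi\mapsto\mathcal P_{\mathcal T}(\phi-R(\gamma))(\gamma)$ defines another stability condition with central charge $Z_{\mathcal T}$. It satisfies (P), by Lemma 3.1 and the Gepner property of $\sigma$. Hence it equals $\sigma_{\mathcal T}$. ∎

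## 4. Adding a variable

Let $S=S'[x]$, with $\xi=\deg x\in L$ and $\theta=R(\xi)>0$. Let $W\in S_c$ be any potential, and put $W_0=W|_{x=0}$. Write $\mathcal D=\mathrm{MF}^L(S,W)$ and $\mathcal C=\mathrm{MF}^L(S',W_0)$. Let $r\colon\mathcal D\to\mathcal C$ be restriction to $x=0$. By (M1), $rX\ne0$ whenever $X\ne0$.

**Theorem 4.1.** *Let $\sigma=(Z,\mathcal P)$ be a Gepner stability condition on $\mathcal C$. Then $\mathcal D$ has a Gepner stability condition $\tilde\sigma$ with central charge $Z\circ r$. There is a constant $C$ such that every $X\ne0$ satisfies*
$$0\le\phi^-_{\tilde\sigma}(X)-\phi^-_\sigma(rX)\le\epsilon_\theta,\qquad 0\le\phi^+_\sigma(rX)-\phi^+_{\tilde\sigma}(X)\le\epsilon_\theta,\qquad m_\sigma(rX)\le C\,m_{\tilde\sigma}(X).$$

### 4.1 The master space

Keep $L'$, $\mathcal T$ and $\sigma_{\mathcal T}$ from §3. Grade $\tilde S=S'[t,u]$ by $L'$, with
$$\deg t=(0,1),\qquad \deg u=\omega:=(\xi,-1).$$
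Then $R(\omega)=0$, and $\tilde W=W|_{x=tu}$ has degree $(c,0)$. Put $\mathcal Q=\mathrm{MF}^{L'}(\tilde S,\tilde W)$. There are two exact functors:
$$\operatorname{sp}\colon\mathcal Q\to\mathcal T\quad(u\mapsto0),\qquad\qquad \operatorname{gen}\colon\mathcal Q\to\mathcal D\quad(u\mapsto1,\ t\mapsto x).$$
The second sends $\tilde S(m,j)$ to $S(m+j\xi)$. Twisting by $\omega$ does not change $\operatorname{gen}$. It preserves phases and masses in $\mathcal T$, because $\sigma_{\mathcal T}$ is Gepner.

A monomial of degree $(l,j)+k\omega$ has the form $f\,t^eu^{e-j+k}$, with $f$ a monomial in $S'$ and $R(\deg f)+e\theta=R(l,j)$. This has three consequences.

- Each graded piece of $\tilde S$ is finite-dimensional.
- For fixed $\gamma\in L'$, we have $\tilde S_{\gamma+k\omega}=0$ for $k\ll0$.
- The colimit of the spaces $\tilde S_{(l,j)+k\omega}$ under multiplication by $u$ is $S_{l+j\xi}$.

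The last one gives
$$\operatorname{Hom}_{\mathcal D}(\operatorname{gen}\tilde X,\operatorname{gen}\tilde Y)=\varinjlim_k\operatorname{Hom}_{\mathcal Q}(\tilde X,\tilde Y(k\omega)).\tag{4.1}$$

**Lemma 4.2.** *If $\phi^-(\operatorname{sp}\tilde X)>\phi^+(\operatorname{sp}\tilde Y)$, then $\operatorname{Hom}(\operatorname{gen}\tilde X,\operatorname{gen}\tilde Y)=0$.*

*Proof.* There are exact sequences of complexes
$$0\to\operatorname{hom}^\bullet(\tilde X,\tilde Y((k-1)\omega))\xrightarrow{u}\operatorname{hom}^\bullet(\tilde X,\tilde Y(k\omega))\to\operatorname{hom}^\bullet(\operatorname{sp}\tilde X,\operatorname{sp}\tilde Y(k\omega))\to0.$$
The last complex has no $H^0$. So multiplication by $u$ maps onto $\operatorname{Hom}(\tilde X,\tilde Y(k\omega))$ for every $k$. These groups vanish for $k\ll0$, hence for all $k$. Now apply (4.1). ∎

**Lemma 4.3.** *The object $r(\operatorname{gen}\tilde X)$ is an iterated extension of the objects $(r_j\operatorname{sp}\tilde X)(j\xi)$. In particular $Z(r\operatorname{gen}\tilde X)=Z_{\mathcal T}(\operatorname{sp}\tilde X)$.*

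*Proof.* Modulo $t$, a component of $\delta$ from $\tilde S(m,j)$ to $\tilde S(m',j')$ vanishes if $j'>j$. Otherwise it lies in $S'u^{j-j'}$. So $\delta\bmod t$ is triangular with respect to $j$, and its diagonal blocks are the differentials of the $r_j\operatorname{sp}\tilde X$. Now set $u=1$. ∎

A *model* of $X\in\mathcal D$ is an object $\tilde X\in\mathcal Q$ with $\operatorname{gen}\tilde X\cong X$. Every $X$ has the *trivial model* obtained by substituting $x=tu$. Its special fibre is $rX\boxtimes O(0)$.

Call a model *optimal* if it minimizes $m(\operatorname{sp}\tilde X)$ among all models of $X$. Optimal models exist by (S1).

**Lemma 4.4.** *Let $\tilde X$ be an optimal model. Let $A\to\operatorname{sp}\tilde X\to B$ be a triangle with $\phi^-(A)>\phi^+(B)$. Then there is a triangle $\tilde A\to\tilde X\to\tilde B$ in $\mathcal Q$ with $\operatorname{sp}\tilde A\cong A$ and $\operatorname{sp}\tilde B\cong B$, in which $\tilde B$ is optimal.*

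*Proof.* Note that $m(\operatorname{sp}\tilde X)=m(A)+m(B)$.

The factorization $\operatorname{sp}\tilde X$ is homotopy equivalent to $A\oplus B$ with an upper triangular differential. Elementary factorizations lift to contractible objects of $\mathcal Q$. By (M1), after adding elementary summands to $\tilde X$ and to $A$, we may assume that the homotopy equivalence is an isomorphism. Then $\tilde X=A[u]\oplus B[u]$ as a graded module, and
$$\delta=\begin{pmatrix}\delta_{11}&\delta_{12}\\ \delta_{21}&\delta_{22}\end{pmatrix},\qquad \delta_{11}\equiv\delta_A,\quad\delta_{22}\equiv\delta_B,\quad\delta_{21}\equiv0\pmod u.$$

Suppose $\delta_{21}=u^k\gamma$ with $k\ge1$. We show that a change of basis makes $\delta_{21}$ divisible by $u^{k+1}$.

The equation $\delta^2=\tilde W$ gives $\gamma\delta_{11}+\delta_{22}\gamma=0$. So the reduction of $\gamma$ modulo $u$ is a morphism $\bar\gamma\colon A\to B(-k\omega)[1]$. Consider
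$$\tilde X'=A[u]\oplus B[u](-k\omega),\qquad \delta'=\begin{pmatrix}\delta_{11}&u^k\delta_{12}\\ \gamma&\delta_{22}\end{pmatrix}.$$
This is a factorization of $\tilde W$ with the same generic fibre as $\tilde X$. There is a triangle $B(-k\omega)\to\operatorname{sp}\tilde X'\to A$ with connecting map $\pm\bar\gamma$. If $\bar\gamma\ne0$ in $\mathcal T$, Lemma 2.1 gives
$$m(\operatorname{sp}\tilde X')<m(A)+m(B)=m(\operatorname{sp}\tilde X),$$
contrary to optimality.

So $\bar\gamma=\delta_Bs-s\delta_A$ for a map $s\colon A\to B$ of degree $-k\omega$. Conjugate $\delta$ by $\left(\begin{smallmatrix}1&0\\u^ks&1\end{smallmatrix}\right)$. This does not change $\delta$ modulo $u$. The new lower left entry is
$$u^k(\gamma+s\delta_{11}-\delta_{22}s)-u^{2k}s\delta_{12}s,$$
which is divisible by $u^{k+1}$.

The entries of $\delta_{21}$ lie in fixed finite-dimensional graded pieces of $\tilde S$. After finitely many steps we therefore have $\delta_{21}=0$. Then $\tilde A=A[u]$ is a subfactorization of $\tilde X$, with quotient $\tilde B=B[u]$.

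It remains to show that $\tilde B$ is optimal. Let $\tilde B'$ be any model of $\operatorname{gen}\tilde B$. By (4.1), the connecting map $\operatorname{gen}\tilde B\to\operatorname{gen}\tilde A[1]$ comes from a map $\tilde B'\to\tilde A(k\omega)[1]$ for some $k$. Its cone, shifted by $[-1]$, is a model of $\operatorname{gen}\tilde X$. By Lemma 2.1 the special fibre of this model has mass at most $m(A)+m(\operatorname{sp}\tilde B')$. Optimality of $\tilde X$ gives $m(\operatorname{sp}\tilde B')\ge m(B)$. ∎

### 4.2 Proof of Theorem 4.1

Let $\tilde{\mathcal P}(\phi)\subset\mathcal D$ consist of the objects having a model with special fibre in $\mathcal P_{\mathcal T}(\phi)$. These subcategories are additive. They are compatible with shifts and with twists by $L$, because $\sigma_{\mathcal T}$ is Gepner.

Lemma 4.2 shows that there are no morphisms from larger to smaller phase. It also shows that $\operatorname{sp}\tilde X=0$ implies $\operatorname{gen}\tilde X=0$. By Lemma 4.3, every nonzero $X\in\tilde{\mathcal P}(\phi)$ therefore has $Z(rX)\in\mathbb R_{>0}e^{i\pi\phi}$.

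Let $\tilde X$ be an optimal model of $X\ne0$. Apply Lemma 4.4 with $A$ the first HN factor of $\operatorname{sp}\tilde X$, and repeat with $\tilde B$. We obtain a filtration of $X$ whose factors have models with special fibres the HN factors of $\operatorname{sp}\tilde X$. These factors are nonzero, since their central charges are nonzero by Lemma 4.3. So this is an HN filtration. Thus $\tilde{\mathcal P}$ is a slicing, and $\tilde\sigma=(Z\circ r,\tilde{\mathcal P})$ satisfies
$$\phi^\pm_{\tilde\sigma}(X)=\phi^\pm(\operatorname{sp}\tilde X),\qquad m_{\tilde\sigma}(X)=m(\operatorname{sp}\tilde X).$$

Lemmas 2.1 and 4.3 and Proposition 3.2 give
$$m_\sigma(rX)\le\mu(\operatorname{sp}\tilde X)\le C\,m_{\tilde\sigma}(X).$$
Hence $\tilde\sigma$ has the support property for the class map $v\circ r$.

By Lemma 4.3, $\phi^-_\sigma(rX)\ge\alpha^-(\operatorname{sp}\tilde X)$. So (3.6) gives $\phi^-_{\tilde\sigma}(X)\le\phi^-_\sigma(rX)+\epsilon_\theta$.

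For the opposite bound, use the trivial model. By (P), its special fibre has the same HN phases as $rX$. There is a nonzero map from $X$ to its last HN factor, so Lemma 4.2 gives $\phi^-_\sigma(rX)\le\phi^-_{\tilde\sigma}(X)$.

The two bounds for $\phi^+$ follow in the same way, using $\alpha^+$ and the first HN factor. ∎

### 4.3 Proof of Theorem A

For $n=0$ we have $W=0$, and $\mathrm{MF}^L(\mathbb C,0)$ is the semisimple category of finite-dimensional $\hat L$-graded vector spaces. Declare $\mathbb C(m)$ to be stable of phase $R(m)$ and mass one. The central charge takes values in the lattice generated by finitely many roots of unity. Every semistable class is a positive integer multiple of one of these roots, so the support property holds. This stability condition is Gepner.

Now apply Theorem 4.1 successively to the potentials $W(x_1,\dots,x_k,0,\dots,0)$ for $k=1,\dots,n$. The composite restriction functor is $X\mapsto X/\mathfrak mX$, so the resulting central charge is $Z_G$. If $X$ is minimal, then $X/\mathfrak mX$ has mass $\operatorname{rk}X$ and extreme phases $R^\pm(X)$. The estimates of Theorem A follow by combining those of Theorem 4.1. ∎

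## 5. Uniqueness

Keep the notation of §4, and write $W=W_0+xW'$. Following [HO, §4.1], define an exact functor $\Psi\colon\mathcal C\to\mathcal D$ by
$$\Psi E=E[x]\oplus E[x](h-\xi),\qquad \delta_{\Psi E}=\begin{pmatrix}\delta_E&x\\W'&-\delta_E\end{pmatrix}.$$
For a homogeneous polynomial $f$, put $K_fX=\operatorname{Cone}\big(f\colon X(-\deg f)\to X\big)$.

**Lemma 5.1.** *For $X\in\mathcal D$ we have $\Psi(rX)\cong K_xX$.*

*Proof.* In a homogeneous basis write $\delta=\delta_0+x\delta_1$, with $\delta_0$ defined over $S'$. The equation $\delta^2=W$ gives $\delta_1\delta_0+\delta\delta_1=W'$. Hence
$$\begin{pmatrix}1&0\\\delta_1&1\end{pmatrix}\begin{pmatrix}\delta&x\\0&-\delta\end{pmatrix}\begin{pmatrix}1&0\\-\delta_1&1\end{pmatrix}=\begin{pmatrix}\delta_0&x\\W'&-\delta_0\end{pmatrix}.\qquad∎$$

We need Knörrer periodicity [Kn] for arbitrary $W_0$. This is covered by [HO, §2.7]; we include a short proof.

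**Lemma 5.2.** *Assume $0<\theta<2$, and let $\deg y=c-\xi$. Then*
$$\kappa\colon\mathcal C\to\mathrm{MF}^L(S'[x,y],W_0+xy),\qquad \kappa E=\Psi(E[y]),$$
*is an equivalence. Here $\Psi$ is formed for the potential $W_0+xy$.*

*Proof.* The functor $\kappa$ is the tensor product with the factorization $(x,y)$ of $xy$. The full graded endomorphism complex of that factorization has cohomology $\mathbb C\cdot\mathrm{id}$. So $\kappa$ is fully faithful by the Künneth formula.

Let $X$ be an object of the target, and put $E=X|_{x=y=0}$. Differentiating $\delta^2=W_0+xy$ shows that $x$ and $y$ act null-homotopically on every object. So $X$ is a direct summand of $K_yK_xX$. Applying Lemma 5.1 first to the variable $x$ and then to the variable $y$, we get
$$K_yK_xX\cong\Psi K_y(X|_{x=0})\cong\Psi K_y(E[y])\cong K_y\kappa E.$$
The last object is a cone of a map between objects in the image of $\kappa$, so it lies in that image. By (M2), so does $X$. ∎

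Theorem 4.1 has no upper bound on the weight of the new variable. We can therefore use it to remove a variable as well.

**Proposition 5.3.** *Assume $0<\theta<2$. Let $I=[e^-,e^+]$, where $e^-=\min\{0,1-\theta\}$ and $e^+=\max\{0,1-\theta\}$. For every Gepner stability condition $\sigma$ on $\mathcal D$, with central charge $Z$, there is a Gepner stability condition $\bar\sigma$ on $\mathcal C$, with central charge $\bar Z$, such that for all $X\ne0$*
$$\bar Z(rX)=(1-e^{-i\pi\theta})Z(X),\qquad \phi^\pm_{\bar\sigma}(rX)-\phi^\pm_\sigma(X)\in I.\tag{5.1}$$

*Proof.* Add a variable $p$ of degree $c-\xi$, so that $R(\deg p)=2-\theta>0$. Theorem 4.1 extends $\sigma$ to a Gepner stability condition on $\mathrm{MF}^L(S[p],W+xp)$.

Put $y=p+W'$. Then $S[p]=S'[x,y]$ and $W+xp=W_0+xy$. Use the equivalence $\kappa$, which commutes with twists, to transport the extension to a Gepner stability condition $\bar\sigma$ on $\mathcal C$.

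We have $(\kappa E)|_{p=0}=\Psi E$. By Lemma 5.1, $(\kappa\,rX)|_{p=0}\cong K_xX$, which is an extension of $X(-\xi)[1]$ by $X$. This proves the formula for $\bar Z$. Theorem 4.1 shows that the $\bar\sigma$-phases of $rX$ lie between the extreme $\sigma$-phases of $K_xX$. Therefore
$$\phi^-_\sigma(X)+e^-\le\phi^-_{\bar\sigma}(rX)\le\phi^+_{\bar\sigma}(rX)\le\phi^+_\sigma(X)+e^+.\tag{5.2}$$

Next we claim that
$$\operatorname{Hom}(X,Y)\ne0\quad\Longrightarrow\quad\phi^-_{\bar\sigma}(rX)\le\phi^+_{\bar\sigma}(rY).\tag{5.3}$$
Suppose the inequality fails. Then $\operatorname{Hom}(rX,rY(-k\xi))=0$ for all $k\ge0$, because twisting by $-\xi$ lowers phases. As in Lemma 4.2, multiplication by $x$ then maps $\operatorname{Hom}(X,Y(-(k+1)\xi))$ onto $\operatorname{Hom}(X,Y(-k\xi))$ for all $k\ge0$. These groups vanish for $k\gg0$, since $S$ is positive. So $\operatorname{Hom}(X,Y)=0$, which proves (5.3).

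Let $A\to X$ and $X\to B$ be the nonzero maps from the first HN factor and to the last HN factor of $X$. By (5.2) and (5.3),
$$\phi^+_\sigma(X)+e^-\le\phi^-_{\bar\sigma}(rA)\le\phi^+_{\bar\sigma}(rX),\qquad \phi^-_{\bar\sigma}(rX)\le\phi^+_{\bar\sigma}(rB)\le\phi^-_\sigma(X)+e^+.$$
Together with (5.2), these inequalities prove (5.1). ∎

**Proof of Theorem B.** We show by induction on $n$ that any two Gepner stability conditions lie in the same $\mathbb C$-orbit.

Let $n=0$. Each $\mathbb C(m)$ is a direct summand of its first HN factor, so it is semistable for every stability condition. A Gepner stability condition is therefore determined by the phase and mass of $\mathbb C(0)$.

Let $n>0$ and $x=x_n$. Let $\sigma_1,\sigma_2$ be Gepner stability conditions on $\mathcal D$, and choose $\bar\sigma_1,\bar\sigma_2$ by Proposition 5.3. By induction these lie in the same $\mathbb C$-orbit. Acting on $\sigma_2$ and $\bar\sigma_2$ by the same complex number preserves (5.1), so we may assume $\bar\sigma_1=\bar\sigma_2$.

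Since $e^{-i\pi\theta}\ne1$, (5.1) shows that $\sigma_1$ and $\sigma_2$ have the same central charge. The interval $I$ has length $|1-\theta|$, so (5.1) also gives
$$|\phi^\pm_{\sigma_1}(X)-\phi^\pm_{\sigma_2}(X)|\le|1-\theta|<1\quad\text{for all }X\ne0.$$
By (S2), $\sigma_1=\sigma_2$. This completes the induction.

The remaining assertions are trivial for the zero category. Otherwise, the elements of $\mathbb C$ that fix $Z_G$ are exactly the even integers.

Let $g$ be a graded automorphism fixing $W$. It commutes with twists and preserves $Z_G$, so it shifts all $\sigma_G$-phases by some even integer $2k$. Every power of $g$ preserves $R^\pm(X)$. The phase bounds of Theorem A then force $k=0$. ∎

## 6. Isolated singularities

Now let $L=\mathbb Z$, and let $W\in\mathfrak m^2$ have an isolated critical point. Every variable occurs in $W$. So $a_i<d$ for all $i$, and Theorems A and B both apply.

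We use two standard facts. The Serre functor is $\tau^{-\sum a_i}[n]$ [To1, §2.2]. The numerical Grothendieck group $K_{\mathrm{num}}$, which is the quotient of $K_0$ by the radical of the Euler form $\chi$, has finite rank, by the Riemann–Roch formula of [PV].

**Proof of Corollary C.** Existence and uniqueness follow from Theorems A and B. It remains to prove the numerical assertions.

The partial derivatives of $W$ act null-homotopically on every object. Choose $M$ such that each $x_i^M$ lies in the Jacobian ideal. Then any object $Y$ is a direct summand of $K_{x_1^M}\cdots K_{x_n^M}Y$. This is an iterated extension of $M^n$ twists of $K_{x_1}\cdots K_{x_n}Y$.

By exactness of the Koszul complex, $\operatorname{hom}^\bullet(X,K_{x_1}\cdots K_{x_n}Y)$ is quasi-isomorphic to $\operatorname{hom}^\bullet(X/\mathfrak mX,Y/\mathfrak mY)$. Therefore
$$\sum_k\dim\operatorname{Hom}^k(X,Y)\le M^n\operatorname{rk}X\cdot\operatorname{rk}Y.\tag{6.1}$$
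Combining this with $\operatorname{rk}X\le C\,m(X)$ gives the stated bound on morphism spaces.

Let $\mathbb C^{\mathrm{st}}$ be the Koszul factorization of the residue field, obtained by applying the $n$ functors $\Psi$ to $\mathbb C(0)$. The complex $\operatorname{hom}^\bullet(X,\mathbb C^{\mathrm{st}}(l))$ is quasi-isomorphic to $\operatorname{hom}^\bullet(X/\mathfrak mX,\mathbb C(l))$. Hence
$$Z_G(X)=\sum_{l=0}^{d-1}e^{2\pi il/d}\,\chi(X,\mathbb C^{\mathrm{st}}(l)),$$
so $Z_G$ is numerical.

Choose objects $G_1,\dots,G_s$ such that $\|w\|=\sum_k|\chi(w,G_k)|$ is a norm on $K_{\mathrm{num}}\otimes\mathbb R$. For semistable $X$, (6.1) and Theorem A give
$$\|[X]\|\le C'\operatorname{rk}X\le C''|Z_G(X)|.$$
This is the support property on $K_{\mathrm{num}}$. ∎

**Proof of Corollary D.** The Serre functor is a power of $\tau$ up to shift. So $\sigma_G$, and every stability condition in its orbit, is Serre-invariant.

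Assume $d\ge3$ and $\gcd(\sum a_i,d)=1$. Since $\tau^d=[2]$, the functor $\tau$ is in turn a power of the Serre functor up to shift. Let $\sigma=(Z,\mathcal P)$ be Serre-invariant. Then there is $(A,f)\in\widetilde{\mathrm{GL}}{}^+_2(\mathbb R)$ with
$$Z\circ\tau=A\circ Z,\qquad \tau\mathcal P(\phi)=\mathcal P(f(\phi)).$$

Suppose the image of $Z$ lies in a real line. Then all phases lie in one coset of $\mathbb Z$, and $\tau$ shifts them by an integer $k$ with $dk=2$. This is impossible for $d\ge3$.

So the image of $Z$ spans $\mathbb C$ over $\mathbb R$, and $A^d=1$. An element of finite order in $\mathrm{GL}_2^+(\mathbb R)$ is conjugate in that group to a rotation. After moving $\sigma$ within its orbit, we may assume that $A$ is a rotation. Then $f(\phi)=\phi+s$ for some $s$, and $\tau^d=[2]$ gives $s=2/d$. Thus $\sigma$ is Gepner, and Theorem B places it in the orbit of $\sigma_G$. ∎
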